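\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\overline{\Omega}}
\newcommand{\cD}{\overline{\Delta}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent{\bf #1:} {\it #2}\par\smallskip}

\begin{document}

\title[Smooth solutions of the homogeneous Monge--Amp\`ere equation]
{Smooth solutions of the homogeneous complex Monge--Amp\`ere equation on strongly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

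\subjclass[2020]{Primary 32W20, 35B65; Secondary 32F17, 32V40, 35J96, 35Q15}
\keywords{Homogeneous complex Monge--Amp\`ere equation, Monge--Amp\`ere foliations, analytic discs, strongly linearly convex domains}

\begin{abstract}
On a smooth strongly pseudoconvex domain, the Dirichlet problem for the homogeneous complex Monge--Amp\`ere equation with smooth data has in general only a $C^{1,1}$ solution. We exhibit an open set of data for which the solution is $C^\infty$ up to the boundary, and real analytic when the data are. This set is nonempty on every strongly linearly convex domain. The corresponding solutions are foliated by discs which shrink to points at elliptic tangencies with the boundary. Ellipticity is sharp: if a smooth solution has a single non-elliptic tangency, then arbitrarily small perturbations of its boundary values destroy its smoothness.
\end{abstract}
\maketitle
\tableofcontents

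\section{Introduction}

Let $\Omega\subset\C^n$, $n>1$, be a bounded strongly pseudoconvex domain with smooth (that is, $C^\infty$) boundary. This paper concerns the classical Dirichlet problem for the homogeneous complex Monge--Amp\`ere (HCMA) equation,
\begin{equation}\label{eq:MA}
\begin{cases}
u\in{\rm Psh}(\Omega)\cap C(\cO),\\
(dd^cu)^n=0 &\text{on }\Omega,\\
u=\phi &\text{on }\partial\Omega .
\end{cases}
\end{equation}
By Bedford--Taylor \cite{BT} it has a unique solution $u_\phi$, which is the largest plurisubharmonic function with boundary values at most $\phi$. For smooth $\phi$ the solution is of class $C^{1,1}$ \cite{BT,Krylov}. In contrast with the nondegenerate equation \cite{CKNS}, it need not be $C^2$ \cite{BF,GS}. Our purpose is to give a geometric condition, open in the data, under which $u_\phi$ is smooth up to the boundary, and to show that this condition is sharp.

Our starting point is the work of Wang \cite{Wang} on the pluricomplex Poisson kernel, which draws attention to two problems. One is uniqueness for the HCMA equation with a boundary singularity, which has since been disproved \cite{Wang26}. The other is to understand regularity beyond $C^{1,1}$. Such regularity is known for solutions with one interior pole on strongly convex domains (Lempert \cite{L81,L83}), for solutions with one boundary pole (Bracci--Patrizio \cite{BP}, Wang \cite{Wang}; see also \cite{HW}), for perturbations of a spherical shell (Moriy\'on \cite{Moriyon}), and for an open set of data on the product of a disc with a compact K\"ahler manifold (Donaldson \cite{Donaldson}). In all these cases the leaves of the Monge--Amp\`ere foliation cross the boundary transversally. We refer to \cite{Bedford,Kallel} for related perturbation results and to \cite{LV,RWN15} for obstructions in the K\"ahler setting.

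Problem \eqref{eq:MA} behaves differently. Already for $u=|z_2|^2$ on the unit ball of $\C^2$ the leaves become tangent to the boundary and shrink to points. At those points the boundary is characteristic for the linearized equation, the Riemann--Hilbert problem for the leaves degenerates, and the set where this happens moves with the data. As far as we know, it was not known even on the ball whether \eqref{eq:MA} has smooth solutions for an open set of boundary values.

To state the results we need some terminology. Write $H_v(X,Y)=\sum v_{j\bar k}X_j\overline{Y_k}$ for the complex Hessian of a real function $v$. A \emph{smooth solution} is a function $u\in C^\infty(\cO)$ with $H_u\ge0$ and $\det H_u=0$; it solves \eqref{eq:MA} for its own boundary values. We call it \emph{stable} if $u_\phi\in C^\infty(\cO)$ for all $\phi$ in a neighborhood of $u|_{\partial\Omega}$ in $C^\infty(\partial\Omega)$.

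Where $H_u$ has rank $n-1$, its kernel $L$ is an integrable field of complex lines. The leaves are complex curves on which $u$ is harmonic and $u_z=(\partial u/\partial z_1,\dots,\partial u/\partial z_n)$ is holomorphic \cite{BK}. A \emph{disc leaf} is an embedded closed disc in $\cO$ which is tangent to $L$ and meets $\partial\Omega$ transversally, precisely along its boundary circle. A \emph{tangency} is a point $p\in\partial\Omega$ at which $H_u$ has rank $n-1$ and $L_p$ is tangent to $\partial\Omega$. If $\rho$ is a defining function of $\Omega$ and $Z$ is a $(1,0)$ vector field spanning $L$ near a tangency $p$, the number
$$
\gamma(p):=\frac{|ZZ\rho|}{H_\rho(Z,Z)}(p)
$$
does not depend on $\rho$ or $Z$. We call $p$ \emph{elliptic} if $\gamma(p)<1$ and \emph{hyperbolic} if $\gamma(p)>1$. Ellipticity means that $\rho$ has a nondegenerate minimum at $p$ in the direction of the foliation.

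\begin{definition}
A smooth solution is \emph{elliptic} if its complex Hessian has rank $n-1$ on $\cO$, all its tangencies are elliptic, and every other point of $\cO$ lies on a disc leaf.
\end{definition}

Our main result says that elliptic solutions persist when both the domain and the boundary values are perturbed. In its statement $W$ is a bounded open set, and $\rho_0\in C^\infty(\overline W)$ is a strictly plurisubharmonic defining function of a domain $\Omega_0=\{\rho_0<0\}\Subset W$.

\begin{thmx}\label{thm:A}
Let $u_0$ be an elliptic solution on $\Omega_0$, extended smoothly to $\overline W$. Then $(\rho_0,u_0)$ has an open neighborhood $\mathcal U$ in $C^\infty(\overline W)\times C^\infty(\overline W)$ with the following property. For every $(\rho,\Phi)\in\mathcal U$, the solution of \eqref{eq:MA} on $\Omega=\{\rho<0\}$ with $\phi=\Phi|_{\partial\Omega}$ belongs to $C^\infty(\cO)$ and is elliptic. If $\partial\Omega$ and $\phi$ are real analytic, this solution extends real analytically to a neighborhood of $\cO$.
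\end{thmx}

The next result shows that the threshold $\gamma=1$ cannot be improved. Its only hypothesis on the smooth solution concerns one boundary point.

\begin{thmx}\label{thm:B}
A smooth solution which has a tangency $p$ with $\gamma(p)\ge1$ is not stable.
\end{thmx}

Together, the two theorems decide stability whenever the foliation is given by the fibers of a map. Call a smooth solution \emph{fibered} if its complex Hessian has rank $n-1$ on $\cO$ and $L=\ker d\pi$ for a smooth submersion $\pi$ of $\cO$ into a connected noncompact manifold. Examples are the functions $\psi\circ\pi$, where $\pi$ is a holomorphic submersion of a neighborhood of $\cO$ into $\C^{n-1}$ and $\psi$ is smooth and strictly plurisubharmonic. By \cite{BP,Wang}, another example is the pluricomplex Poisson kernel of a smooth strongly convex domain containing $\cO$.

\begin{thmx}\label{thm:C}
A fibered solution is stable if and only if all its tangencies are elliptic. In that case it is an elliptic solution.
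\end{thmx}

For instance, $|z_2+az_1^2|^2$ is stable on the unit ball of $\C^2$ exactly when $|a|<1/2$. We make no claim about the stability of solutions outside the scope of Theorems \ref{thm:A} and \ref{thm:B}, such as solutions with only elliptic tangencies but with non-closed leaves.

Finally, we record two consequences whose hypotheses do not involve a solution given in advance. Recall that $\Omega$ is \emph{strongly linearly convex} if $|\sum\rho_{jk}X_jX_k|<H_\rho(X,X)$ for all nonzero $X\in T^{1,0}\partial\Omega$.

\begin{thmx}\label{thm:D}\leavevmode
\begin{enumerate}[label={\rm(\roman*)},leftmargin=2pc]
\item Let $\Omega$ be strongly linearly convex and $\phi\in C^\infty(\partial\Omega)$. For all sufficiently large $C$, the solution of \eqref{eq:MA} with boundary values $\phi+C(|z_2|^2+\dots+|z_n|^2)$ is smooth and stable. Moreover, a smooth bounded strongly pseudoconvex domain is strongly linearly convex if and only if $|z|^2-|\langle z,e\rangle|^2$ is stable on it for every unit vector $e$.
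\item Let $\Phi$ be smooth near $a\in\C^n$, and suppose that the least eigenvalue of $H_\Phi(a)$ is simple. Then on every sufficiently small ball centered at $a$, the solution of \eqref{eq:MA} with boundary values $\Phi$ is smooth and stable.
\end{enumerate}
In both cases the solution is real analytic up to the boundary if the data are real analytic.
\end{thmx}

The hypothesis on the eigenvalue in (ii) cannot be dropped. For $\Phi=(|z_1|^2-|z_2|^2)^2$ the solution on the ball $\{|z|<r\}\subset\C^2$ is $\max\{0,2|z_1|^2-r^2,2|z_2|^2-r^2\}^2$, which is the example of Gamelin--Sibony \cite{GS}.

Let us describe the method. The description of leaves as discs attached to a real submanifold of the cotangent bundle is due to Lempert \cite{L81,L83}, Semmes \cite{Semmes} and Donaldson \cite{Donaldson}. Local versions of Donaldson's theorem appear in work of Ross--Witt Nystr\"om \cite{RWN17} and Yao \cite{Yao}. Theorem \ref{thm:RH} below is a result of the same kind near one disc leaf, and the regularity of its discs is obtained by a parameter trick in the spirit of Angenent \cite{Angenent}. The main work is at the tangencies. We locate them from the $3$-jet of the data, construct a global subsolution which is accurate to fourth order there, and apply Theorem \ref{thm:RH} at all scales of a non-isotropic dilation. The picture resembles that of Bishop discs at an elliptic complex tangent \cite{Bishop,KW,BG,Huang}, and our terminology comes from there. Theorem \ref{thm:B} rests on a conflict between two facts: smooth solutions have rigid Taylor series at a hyperbolic tangency, while positive superharmonic functions on a sector cannot vanish to high order at its vertex.

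Section \ref{sec:prelim} describes the foliation near an elliptic tangency and treats the Riemann--Hilbert problem. Sections \ref{sec:A} and \ref{sec:B} contain the proofs of Theorems \ref{thm:A} and \ref{thm:B}, and Theorems \ref{thm:C} and \ref{thm:D} are deduced in Section \ref{sec:CD}. The canonical coordinates used throughout are constructed in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The foliation near a tangency}
Functions in $C^\infty(\cO)$ are tacitly extended smoothly past the boundary; the extension is not assumed to satisfy any equation. Write $z=(z_1,z')=(z_1,z'',z_n)$ and $x=\re z_n$. We give $z_1$ weight $1$ and the other variables weight $2$, and set
$$
\delta_r(z):=(rz_1,r^2z'),\qquad Q_c(z_1):=|z_1|^2+\re(cz_1^2).
$$
Let $\mathcal P_m$ be the space of real polynomials in $z,\bar z$ which are homogeneous of weight $m$. The symbol $O_m$ denotes a smooth function whose Taylor series at $0$ has no terms of weight less than $m$. Equivalently, it is $O(t^m)$ along every smooth curve through $0$ whose velocity at $0$ lies in the $z_1$-axis. So this notion depends on the coordinates only through that tangent line.

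By Theorem \ref{thm:normal}, a tangency $p$ of a smooth solution $u$ admits \emph{canonical coordinates}, given by a polynomial automorphism of $\C^n$. In these, $p=0$ and, after multiplying $\rho$ by a positive constant and subtracting a pluriharmonic polynomial from $u$,
\begin{equation}\label{eq:normal}
\rho=-x+Q_\gamma(z_1)+O_3,\qquad u=|z'|^2+O_5,\qquad \gamma=\gamma(p).
\end{equation}
Near $p$ the line field $L$ is then spanned by a field $Z=\partial_1+\sum_{j\ge2}O_2\,\partial_j$. For $\zeta\in\C$ put $R_\zeta:=\zeta Z+\bar\zeta\,\overline Z$. We have
\begin{equation}\label{eq:R}
Z\rho=\bar z_1+\gamma z_1+O_2,\qquad R_\zeta z_1=\zeta,\qquad R_\zeta^2\rho(p)=2Q_\gamma(\zeta).
\end{equation}
The real fields $R_\zeta$ commute on $\cO$, because their brackets lie in $L$ and annihilate $z_1$.

\begin{lemma}\label{lem:ell}
Let $S$ be the set of tangencies of a smooth solution, and let $p\in S$ be elliptic. There is a submanifold $\Sigma\ni p$ of $\C^n$ with $T_p\Sigma\oplus L_p=\C^n$ such that a neighborhood of $p$ in $\cO$ is the disjoint union of sets $D_y\ni y$, $y\in\Sigma\cap\cO$. Here $D_y$ is a disc leaf if $y\in\Omega$, $D_y=\{y\}\subset S$ if $y\in\partial\Omega$, and $D_y$ shrinks to $p$ as $y\to p$. Near $p$ the set $S$ is a manifold, and $T_pS\oplus L_p=T_p\partial\Omega$. The function equal to $-\min_{D_y}\rho$ on $D_y$ is smooth and comparable to $|\rho|+\dist(\cdot,S)^2$ near $p$.
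\end{lemma}

\begin{proof}
Let $\Sigma$ be a small piece of $\{Z\rho=0\}$. By \eqref{eq:R} and $\gamma<1$, it is a manifold complementary to $L_p$. Since $L_p\subset T_p\partial\Omega$, it meets $\partial\Omega$ transversally, and it does so along $S$. The map $E(\zeta,y):=\exp(R_\zeta)(y)$ is a diffeomorphism near $(0,p)\in\C\times\Sigma$. By \eqref{eq:R}, the function $\zeta\mapsto\rho(E(\zeta,y))$ is strongly convex there, with its minimum at $\zeta=0$.

Let $D_y$ be the image under $E(\cdot,y)$ of the set where this function is nonpositive. It is empty if $\rho(y)>0$ and a point if $\rho(y)=0$. If $\rho(y)<0$, it is a closed disc transversal to $\partial\Omega$ and swept out by curves from $y$ tangent to $L$, so it is a disc leaf. The last assertion holds because, for $z=E(\zeta,y)\in\cO$, the number $-\rho(y)$ is comparable to $|\rho(z)|+|\zeta|^2$, while $\dist(z,S)$ is comparable to $|\zeta|+|\rho(y)|$.
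\end{proof}

\subsection{A Riemann--Hilbert problem}
The following theorem says that a disc leaf persists under perturbation. Its part (iii) identifies the resulting local solution with any weak solution which is not much smaller than the unperturbed one. No pseudoconvexity is assumed. We write $\Delta$ for the unit disc and $a\cdot b=\sum a_jb_j$.

\begin{theorem}\label{thm:RH}
Let $U\subset\C^n$ be bounded and open, and let $\rho_0,u_0\in C^\infty(\overline U)$ with $d\rho_0\ne0$ on $\{\rho_0=0\}$. Suppose that $H_{u_0}$ is semipositive of rank $n-1$ on $\{\rho_0\le0\}$ and that $D\subset U$ is a disc leaf. Then there are an open neighborhood $\mathcal V$ of $(\rho_0,u_0)$ in $C^\infty(\overline U)^2$, an open set $V\supset D$ in $\C^n$, a closed ball $B\subset\R^{2n-2}$ and a number $\varepsilon_0>0$ with the following property. To each $(\rho,\Phi)\in\mathcal V$ one can assign a smooth embedding $F:\cD\times B\to U$ and a smooth function $\tilde u$ on the tube $T:=F(\cD\times B)$ so that:
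\begin{enumerate}[label={\rm(\roman*)},leftmargin=2pc]
\item $V\cap\{\rho\le0\}\subset T\subset\{\rho\le0\}$, the form $H_{\tilde u}$ is semipositive of rank $n-1$, and the sets $F(\cD\times\{y\})$ are disc leaves of $\tilde u$ on whose boundaries $\rho=0$ and $\tilde u=\Phi$.
\item If $(\rho,\Phi)$ depends smoothly on finitely many real parameters, then $F$ and $\tilde u\circ F$ are smooth jointly in all variables. They are jointly real analytic if, near $\{\rho=0\}$, the functions $\rho$ and $\Phi+\mu\rho$ are jointly real analytic for some jointly smooth real function $\mu$.
\item Let $u$ be continuous on $U\cap\{\rho\le0\}$ and plurisubharmonic with $(dd^cu)^n=0$ on $U\cap\{\rho<0\}$. If $u=\Phi$ on $\{\rho=0\}$ and $u\ge u_0-\varepsilon_0$, then $u=\tilde u$ on $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f_0:\cD\to D$ be a conformal parametrization. By Reeb stability the nearby leaves are discs. Since the Riemann map depends smoothly on the conformal structure \cite{ES}, they are parametrized by a diffeomorphism $F_0(\zeta,y)$ which is holomorphic in $\zeta$. Here $y$ is near $0$ in $f_0'(0)^\perp\cong\R^{2n-2}$, and we may require that $f=F_0(\cdot,y)$ satisfy
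\begin{equation}\label{eq:norm}
f(0)=f_0(0)+y,\qquad \arg\langle f'(0),f_0'(0)\rangle=t
\end{equation}
with $t=0$.

Let $\mathcal H$ be the Sobolev algebra $W^{2,2}(\partial\Delta)$, $\mathcal H_\R$ its real part, and $\mathcal A\subset\mathcal H$ the subalgebra of functions extending holomorphically to $\Delta$. For $(f,g,\lambda,\sigma)\in\mathcal A^n\times\mathcal A^n\times\mathcal H_\R\times\R$ with $f$ near $f_0$, set
$$
\Theta(f,g,\lambda,\sigma):=\big(\rho(f),\ g-\Phi_z(f)-(\lambda+i\sigma)\rho_z(f)\big)\in\mathcal H_\R\times\mathcal H^n .
$$
For the data $(\rho_0,u_0)$, the map $\Theta$ vanishes at $f=F_0(\cdot,y)$, $g=(u_0)_z\circ f$, $\lambda=\sigma=0$.

\step{Step 1}{The linearized problem.}
In this step $\rho=\rho_0$ and $u=u_0$, and all derivatives are evaluated along $f_0$. The derivative of $\Theta$ at the solution with $y=0$ is
$$
(\xi,\eta,\dot\lambda,\dot\sigma)\mapsto\big(2\re(\rho_z\cdot\xi),\ \eta-u_{zz}\xi-u_{z\bar z}\bar\xi-(\dot\lambda+i\dot\sigma)\rho_z\big).
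$$
Put $\xi_j:=\partial_{y_j}F_0(\cdot,0)$. Since $u_z$ is holomorphic on the leaves, the maps
$$
J_j:=(\xi_j,\,u_{zz}\xi_j+u_{z\bar z}\bar\xi_j)\quad(1\le j\le2n-2),\qquad J_0:=(f_0',\,u_{zz}f_0')
$$
are holomorphic. At each point of $\cD$ the $\xi_j$ form a real basis of $\C^n/\C f_0'$. Hence the vectors $iu_{z\bar z}\bar\xi_j$ form a real basis of $\{\eta:\eta\cdot f_0'=0\}$. Choose $\eta_0$, holomorphic and smooth on $\cD$, with $\eta_0\cdot f_0'=1$. (Solve this equation in the disc algebra, approximate the solution by a polynomial map $\eta_1$, and divide $\eta_1$ by $\eta_1\cdot f_0'$.) If
\begin{equation}\label{eq:frame}
(\xi,\eta)=\sum a_jJ_j+bJ_0+e\,(0,\eta_0),
\end{equation}
then
$$
\eta-u_{zz}\xi-u_{z\bar z}\bar\xi=2i\sum(\im a_j)\,u_{z\bar z}\bar\xi_j+e\eta_0 .
$$
So if \eqref{eq:frame} vanishes at a point, we find there first $e=0$, then $\im a_j=0$, and finally $a_j=b=0$. Thus we have a holomorphic frame of $\C^{2n}$ over $\cD$, and every $(\xi,\eta)\in\mathcal A^{2n}$ has a unique representation \eqref{eq:frame} with $a_j,b,e\in\mathcal A$.

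The function $m:=\zeta\rho_z\cdot f_0'$ is real and positive on $\partial\Delta$, because $D$ is a disc leaf. The linearized equations with right-hand side $(r_1,r_2)$ read
\begin{align}
2m\re(b/\zeta)+2\re\sum a_j\,\rho_z\cdot\xi_j&=r_1,\label{eq:lin1}\\
2i\sum(\im a_j)\,u_{z\bar z}\bar\xi_j+e\eta_0-(\dot\lambda+i\dot\sigma)\rho_z&=r_2.\label{eq:lin2}
\end{align}
Pairing \eqref{eq:lin2} with $\zeta f_0'$ gives
$$
\zeta e-(\dot\lambda+i\dot\sigma)m=\zeta f_0'\cdot r_2.
$$
The mean value of the imaginary part of this equation determines $\dot\sigma$. The imaginary part then determines $e$, and the real part determines $\dot\lambda$. What remains of \eqref{eq:lin2} prescribes the functions $\im a_j$, and so determines each $a_j$ up to a real constant. Finally, \eqref{eq:lin1} prescribes $\re(b/\zeta)$. The derivative is therefore onto. Its kernel is given by
$$
e=\dot\lambda=\dot\sigma=0,\qquad a_j\in\R,\qquad b=b_0+ib_1\zeta-\bar b_0\zeta^2\quad(b_0\in\C,\ b_1\in\R).
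$$
On this kernel, $\big(\xi(0),\im\langle\xi'(0),f_0'(0)\rangle\big)$ is an isomorphism onto $\C^n\times\R$.

\step{Step 2}{The perturbed discs.}
For each $j$, the map $\Theta$ is of class $C^j$ jointly in its arguments and in $(\rho,\Phi)\in C^k(\overline U)^2$, provided $k$ is large. By Step 1 and the implicit function theorem, the system consisting of $\Theta=0$ and \eqref{eq:norm} has a unique solution near the initial one for $(\rho,\Phi)$ in an open neighborhood $\mathcal V_1$ of $(\rho_0,u_0)$, for $y$ near a closed ball $2B$ centered at $0$, and for small $t$. We take these neighborhoods so small that the derivative of the system is invertible at all these solutions. Then the solution is a smooth function of $(y,t)$ and of any additional parameters, and its derivatives depend continuously on the data in the $C^\infty$ topology.

By uniqueness, the solution with parameter $t$ is obtained from the one with $t=0$ by the substitution $\zeta\mapsto e^{it}\zeta$. Derivatives in $t$ are thus angular derivatives, which act on holomorphic functions as $i\zeta\partial_\zeta$. It follows that the components $f=F(\cdot,y)$ and $g=G(\cdot,y)$ of the solution with $t=0$ are smooth on $\cD\times2B$, jointly with the parameters. They converge in $C^\infty$ to $F_0$ and $(u_0)_z\circ F_0$ as $(\rho,\Phi)\to(\rho_0,u_0)$.

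If the data are real analytic near $\{\rho=0\}$, then $\Theta$ is real analytic near its zeros. The solution is then real analytic in $y$, $t$ and the parameters, and the Cauchy estimates for its derivatives show that $F$ and $G$ are real analytic up to $|\zeta|=1$. Replacing $\Phi$ by $\Phi+\mu\rho$ and $\lambda$ by $\lambda-\mu(f)$ changes $\Theta=(\Theta_1,\Theta_2)$ into $(\Theta_1,\Theta_2-\Theta_1\mu_z(f))$. This affects neither $F,G$ nor the invertibility of the derivative. Hence $F$ and $G$ are real analytic under the hypothesis of (ii).

After shrinking $\mathcal V_1$, the map $F$ is an embedding, $\rho\circ F<0$ for $|\zeta|<1$, and $m=\zeta\rho_z(f)\cdot f'>0$ for $|\zeta|=1$. A bounded extension operator extends $F$ to a slightly larger disc, as an embedding $C^1$-close to a fixed one and with $\rho\circ F>0$ for $|\zeta|>1$. This gives a fixed $V$ with the inclusions in (i). Cauchy's theorem and $\Theta=0$ give
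$$
0=\int_0^{2\pi}\re(i\zeta\,g\cdot f')\,d\theta=\int_0^{2\pi}\Big(\frac12\,\partial_\theta\big(\Phi(f)\big)-\sigma m\Big)d\theta,
$$
so $\sigma=0$.

\step{Step 3}{The local solution.}
Define $\tilde u$ on $F(\cD\times2B)$ by
$$
\tilde u(F(\zeta,y)):=\Phi(F(1,y))+2\re\int_1^\zeta G\cdot\partial_\zeta F\,d\zeta .
$$
This has the regularity claimed in (ii). Since $\sigma=0$, we have $2\re(G\cdot dF)=d(\Phi\circ F)$ on $\partial\Delta\times2B$. Hence $\tilde u\circ F=\Phi\circ F$ there. The functions $\partial_{y_j}(\tilde u\circ F)$ and $2\re(G\cdot\partial_{y_j}F)$ are harmonic in $\zeta$ and agree on $\partial\Delta$, so they agree everywhere. Thus $\tilde u_z\circ F=G$. As $G$ is holomorphic in $\zeta$, the vector $\partial_\zeta F$ lies in the kernel of $H_{\tilde u}$. The other $n-1$ eigenvalues are close to those of $H_{u_0}$, hence positive if $\mathcal V_1$ is small. This proves (i) and (ii).

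\step{Step 4}{Comparison with weak solutions.}
Fix a smooth function $0\le\chi\le1$ which vanishes near $F_0(\cD\times B)$ and equals $1$ near $F_0(\cD\times\partial(2B))$. Shrink $\mathcal V_1$ so that the same holds with $F$ in place of $F_0$. Choose $\varepsilon_0>0$, and then $\mathcal V\subset\mathcal V_1$, so that for $(\rho,\Phi)\in\mathcal V$ we have $(\rho,\Phi-2\varepsilon_0\chi)\in\mathcal V_1$ and $\tilde u\le u_0+\varepsilon_0$.

Let $F^\sharp,\tilde u^\sharp$ be associated with $(\rho,\Phi-2\varepsilon_0\chi)$. By uniqueness, $F^\sharp(\cdot,y)=F(\cdot,y)$ for $y\in B\cup\partial(2B)$. Moreover $\tilde u^\sharp=\tilde u$ on the discs with $y\in B$, and $\tilde u^\sharp=\tilde u-2\varepsilon_0$ on the discs with $y\in\partial(2B)$. If $u$ is as in (iii), then $\tilde u^\sharp\le u$ on the whole boundary of $F^\sharp(\cD\times2B)$, and hence inside it by the comparison principle \cite{BT}. In particular $\tilde u\le u$ on $T$. The reverse inequality holds because on each disc $u$ is subharmonic, $\tilde u$ is harmonic, and their boundary values agree.
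\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Let $S_0$ be the set of tangencies of $u_0$. By Lemma \ref{lem:ell} it is a compact submanifold of codimension two in $\partial\Omega_0$. It is not empty. Otherwise $\overline{\Omega_0}$ would be a disc bundle over a closed manifold, and $dd^cu_0$ would restrict to an exact symplectic form on a section of this bundle.

Let $u$ be the solution of \eqref{eq:MA} for the data $(\rho,\Phi)$. Convergence and the symbol $o(1)$ refer to $(\rho,\Phi)\to(\rho_0,u_0)$ in $C^\infty$. In Steps 1--3 the positive constants $c,C$ are uniform for data close to $(\rho_0,u_0)$.

\step{Step 1}{Locating the tangencies.}
For a function $v$, let $\tau(v)$ be the least eigenvalue of $H_v$ with respect to $H_\rho$ on $T^{1,0}\partial\Omega$. The eigenvalue $\tau(\Phi)$ is simple in a fixed neighborhood of $S_0$. Let $X$ be a local field of eigenvectors for it, and let $\nu$ be a $(1,0)$ field with $\nu\rho=1$. On $\partial\Omega$ we have
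$$
H_{\mu\rho}(X,Y)=\mu H_\rho(X,Y)+X\mu\,\overline{Y\rho}
$$
for every real function $\mu$ and every $Y$. Hence $\tau(\Phi+\mu\rho)=\tau(\Phi)+\mu$, with the same eigenvector, and the quantity
\begin{equation}\label{eq:P}
P:=H_v(X,\nu)-\tau(v)H_\rho(X,\nu)-X\tau(v)
\end{equation}
is the same for all $v=\Phi+\mu\rho$. It does not depend on $\nu$ and is linear in $X$. So it is a section of a complex line bundle over a part of $\partial\Omega$.

Consider first the unperturbed data. The function $\tau_0:=\tau(u_0)$ is nonnegative and vanishes on $S_0$. Therefore $d\tau_0=0$ and $P=0$ on $S_0$. We claim that $P$ vanishes transversally there. Use the coordinates \eqref{eq:normal} at a point $p\in S_0$, and put
$$
\ell:=\bar z_1+\gamma z_1,\qquad X_j:=\partial_j-\frac{\partial_j\rho_0}{\partial_n\rho_0}\,\partial_n\quad(j<n).
$$
Then $X_1=\partial_1+(2\ell+O_2)\partial_n$ and $H_{\rho_0}(X_1,X_1)=1+O_1$. For $1<j,k<n$,
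$$
H_{u_0}(X_1,X_1)=4|\ell|^2+O_3,\quad H_{u_0}(X_1,X_j)=O_2,\quad H_{u_0}(X_j,X_k)=\delta_{jk}+O_1 .
$$
The eigenvalue equations give $X=X_1+\sum_{1<j<n}O_2X_j$ and $\tau_0=4|\ell|^2+O_3$. With $\nu=(-2+O_1)\partial_n$ we obtain
$$
P=-4\ell-4\,\partial_1|\ell|^2+O_2=-4(2\ell+\gamma\bar\ell)+O_2 .
$$
Since $\gamma<1$, the real linear map $z_1\mapsto2\ell+\gamma\bar\ell$ is invertible. This proves the claim.

It follows that for nearby data the zero set of $P$ in a fixed small neighborhood of $S_0$ is a compact manifold $S\subset\partial\Omega$, which converges to $S_0$ in $C^\infty$. Choose diffeomorphisms $\Psi$ of $\C^n$, converging to the identity, with $\Psi(\Omega)=\Omega_0$ and $\Psi(S)=S_0$. Choose $\mu\in C^\infty(\overline W)$, converging to $0$, which equals $\tau_0\circ\Psi-\tau(\Phi)$ on $\partial\Omega$ near $S$. Our approximate solution is
$$
v:=\Phi+\mu\rho .
$$
It equals $\phi$ on $\partial\Omega$ and converges to $u_0$. The function $\tau(v)=\tau_0\circ\Psi$ vanishes on $S$ together with its differential. Since also $P=0$ on $S$, formula \eqref{eq:P} shows that $X$ lies in the kernel of $H_v$ at each point of $S$. The least eigenvalue $\lambda_v$ of $H_v$ is simple on $\cO$, and at points of $S$ its differential along $\partial\Omega$ is a multiple of that of $H_v(X,X)=\tau(v)H_\rho(X,X)$. Hence, for $b\in S$,
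\begin{equation}\label{eq:v}
\ker H_v(b)\text{ is a line in }T^{1,0}_b\partial\Omega,\qquad \lambda_v(b)=0,\qquad d(\lambda_v|_{\partial\Omega})(b)=0 .
\end{equation}

\step{Step 2}{A subsolution.}
Put $\omega:=|\rho|+\dist(\cdot,S)^2$. We claim that for every $\varepsilon>0$,
\begin{equation}\label{eq:barrier}
u\ge v-\varepsilon\omega^2\quad\text{on }\cO
\end{equation}
as soon as the data are close enough to $(\rho_0,u_0)$.

By Taylor's formula, a function $f$ which vanishes on $S$ together with $d(f|_{\partial\Omega})$ satisfies $|f|\le C\|f\|_{C^2(\cO)}\,\omega$ on $\cO$. Since $\lambda_{u_0}=0$ on $\Omega_0$, it follows from \eqref{eq:v} that $|\lambda_v|\le o(1)\,\omega$.

Compose the function of Lemma \ref{lem:ell} with a smooth nondecreasing function which is the identity near $0$ and is constant beyond a small value. Extending by that constant, we obtain $s_0\in C^\infty(\overline{\Omega_0})$ which is constant on the leaves of $u_0$ and such that $s:=s_0\circ\Psi$ satisfies $c\,\omega\le s\le C\omega$. Put $\beta:=s\rho$, and let $Z$ be a unit eigenvector of $H_v$ for $\lambda_v$. Then
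$$
H_\beta(Z,Y)=sH_\rho(Z,Y)+Zs\,\overline{Y\rho}+Z\rho\,\overline{Ys}+\rho H_s(Z,Y).
$$
On $S$ we have $s=\rho=0$. We also have $Zs=Z\rho=0$ there, because $Z$ is complex tangent to $\partial\Omega$ and $s\ge0$. Therefore $|H_\beta(Z,Y)|\le C\sqrt\omega\,|Y|$. For the same reason the function
$$
f:=2\re\big(Zs\,\overline{Z\rho}\big)+\rho H_s(Z,Z)
$$
vanishes on $S$ together with $d(f|_{\partial\Omega})$. It vanishes identically for the unperturbed data, so $|f|\le o(1)\,\omega$. Thus
$$
H_\beta(Z,Z)=sH_\rho(Z,Z)+f\ge c\,\omega.
$$
For $a\in\C$ and $Y\perp Z$ we conclude that
$$
H_{v+\varepsilon\beta}(aZ+Y,aZ+Y)\ge(c\varepsilon-o(1))\,\omega|a|^2-C\varepsilon\sqrt\omega\,|a||Y|+(c-C\varepsilon)|Y|^2 .
$$
This is nonnegative if $\varepsilon$ is small and the data are close enough, depending on $\varepsilon$. Then $v+\varepsilon\beta$ is plurisubharmonic with boundary values $\phi$, so $u\ge v+\varepsilon\beta$. Since $|\beta|\le C\omega^2$, the claim follows.

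\step{Step 3}{Smoothness away from $S$.}
Fix $p\in S_0$ and pass to the coordinates \eqref{eq:normal} for $(\rho_0,u_0)$. We multiply $\rho$ by the same constant as $\rho_0$, and subtract the same pluriharmonic polynomial from $u_0,\Phi,v,u$. For $b\in S$ near $p=0$, apply the Gram--Schmidt process to $(X,e_2,\dots,e_n)$, where $X$ spans $\ker H_v(b)$ and has first component $1$. This gives an affine unitary map $A_b$, smooth in $b$, which sends $0$ to $b$ and the $z_1$-axis to $b+\ker H_v(b)$.

Clearly $\rho\circ A_b=O_2$. By \eqref{eq:v}, the function $\det H_v$ and its derivatives along $\ker H_v(b)$ vanish at $b$; this property is independent of the coordinates. Hence the Taylor series of $v\circ A_b$ contains none of the monomials $z_1\bar z_j$ $(1\le j\le n)$, $z_1^2\bar z_1$, or their conjugates. Its part $h_b$ of weight at most $3$ is therefore pluriharmonic. Set
$$
\rho^{b,r}:=r^{-2}\rho\circ A_b\circ\delta_r,\qquad v^{b,r}:=r^{-4}(v\circ A_b-h_b)\circ\delta_r,
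$$
and define $u^{b,r}:=r^{-4}(u\circ A_b-h_b)\circ\delta_r$ for $r>0$. By Taylor's formula, $\rho^{b,r}$ and $v^{b,r}$ are smooth in $(b,r,z)$, including at $r=0$. As $(b,r)\to(0,0)$ and $(\rho,\Phi)\to(\rho_0,u_0)$, they converge in $C^\infty_{\rm loc}(\C^n)$ to
$$
\rho_*:=-x+Q_\gamma(z_1),\qquad u_*:=|z'|^2 .
$$
The ellipse $D_*:=\{(z_1,0,\dots,0,1):Q_\gamma(z_1)\le1\}$ is a disc leaf of this model. Apply Theorem \ref{thm:RH} to it in a large ball $U$, obtaining $\mathcal V,V,\varepsilon_0$.

On $U$ we have $\omega\circ A_b\circ\delta_r\le Cr^2$, so \eqref{eq:barrier} gives $u^{b,r}\ge v^{b,r}-C\varepsilon$ with $C$ independent of $r$. Hence there is $r_0>0$ such that, for all data close enough to $(\rho_0,u_0)$ and all $|b|,|r|\le r_0$, the pair $(\rho^{b,r},v^{b,r})$ lies in $\mathcal V$, and $u^{b,r}\ge u_*-\varepsilon_0$ if $r>0$. Let $F^{b,r}$, $T^{b,r}$ and $\tilde u^{b,r}$ be the corresponding embedding, tube and local solution. By Theorem \ref{thm:RH}(iii),
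\begin{equation}\label{eq:equal}
u^{b,r}=\tilde u^{b,r}\quad\text{on }T^{b,r},\qquad |b|\le r_0,\quad 0<r\le r_0 .
\end{equation}

We next check that the open sets $A_b\delta_r(V)$, $r>0$, cover $O_p\cap\cO\setminus S$ for some neighborhood $O_p$ of $p$ independent of the data. By Lemma \ref{lem:ell}, the map
$$
S\times\C\times\R\ni(b,\zeta,t)\mapsto A_b(\zeta,0,\dots,0,t)
$$
is a local diffeomorphism at $(p,0,0)$ for the unperturbed data. For nearby data it is $C^1$-close to that map. So the image of any prescribed small range of $(b,\zeta,t)$ contains a fixed neighborhood $O_p$ of $p$. On this range
$$
\big|\rho(A_b(\zeta,0,\dots,0,t))+t-Q_\gamma(\zeta)\big|\le\eta\,(|t|+|\zeta|^2),
$$
where $\eta$ is as small as we wish if the range is small and the data are close. Since $Q_\gamma$ is positive definite, a point of $O_p\cap\cO\setminus S$ has $t=r^2>0$ and $Q_\gamma(\zeta/r)\le1+C\eta$. Thus $(\zeta/r,0,\dots,0,1)\in V$, as required.

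Finitely many sets $O_p$ cover $S_0$. The rest of $\overline{\Omega_0}$ is compact, and is covered by finitely many of the sets $V$ which Theorem \ref{thm:RH} associates with the disc leaves of $u_0$ in $U=W$. For nearby data these finitely many sets cover $\cO$, and \eqref{eq:barrier} shows that part (iii) applies to $u$ near each of the chosen leaves. We conclude that $u$ is smooth of rank $n-1$ on $\cO\setminus S$, and that each point of this set lies on a disc leaf.

\step{Step 4}{Smoothness at $S$.}
We keep the notation of Step 3. By Theorem \ref{thm:RH}(ii), $\tilde u^{b,r}(z)$ is smooth on $\{(b,r,z):z\in T^{b,r}\}$, including at $r=0$. Fix $b$, and let $\sum r^j\tilde u_j(z)$ be its Taylor series in $r$, where $z\in T^{b,0}$. We claim that
\begin{equation}\label{eq:poly}
\tilde u_j\in\mathcal P_{j+4}\qquad\text{for all }j\ge0 .
\end{equation}

We have $\rho^{b,0}\in\mathcal P_2$ and $v^{b,0}\in\mathcal P_4$, so $q\mapsto\det H_{v^{b,0}+\rho^{b,0}q}$ maps $\mathcal P_2$ to itself. For the model $(\rho_*,u_*)$ this map vanishes at $q=0$, where its derivative is $q\mapsto(\rho_*q)_{1\bar1}$. The derivative is injective, by the maximum principle on the ellipses $\{Q_\gamma\le x\}$, and hence bijective. If $r_0$ is small and the data are close, as we may assume, the implicit function theorem gives a small zero $q_0\in\mathcal P_2$. The polynomial $v^{b,0}+\rho^{b,0}q_0$ is plurisubharmonic, since its Hessian has zero determinant and is positive definite in $z'$. Theorem \ref{thm:RH}(iii) identifies it with $\tilde u_0$.

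Let $\mathcal L$ be the linearization of $w\mapsto\det H_w$ at $\tilde u_0$. It maps $\mathcal P_{m+2}$ to $\mathcal P_m$, and it is a positive multiple of the Laplacian along the leaves of $\tilde u_0$. So a solution of $\mathcal Lw=0$ on $T^{b,0}$ which vanishes on $\{\rho^{b,0}=0\}$ is zero. In particular, $q\mapsto\mathcal L(\rho^{b,0}q)$ is injective, and hence bijective, on every $\mathcal P_m$.

Let $j\ge1$, and suppose that we have found $q_i\in\mathcal P_{i+2}$, $i<j$, such that
$$
\mathcal E:=\tilde u^{b,r}-v^{b,r}-\rho^{b,r}\sum_{i<j}r^iq_i
$$
vanishes to order $j$ at $r=0$. Then \eqref{eq:poly} holds for indices less than $j$. The coefficient of $r^j$ in $\mathcal E$ is $\tilde u_j-K_j$ for some $K_j\in\mathcal P_{j+4}$. Since $\mathcal E\circ F^{b,r}=0$ for $|\zeta|=1$, this coefficient vanishes on $\{\rho^{b,0}=0\}$. The coefficient of $r^j$ in the equation $\det H_{\tilde u^{b,r}}=0$ expresses $\mathcal L\tilde u_j$ through $\tilde u_0,\dots,\tilde u_{j-1}$, and shows that $\mathcal L\tilde u_j\in\mathcal P_{j+2}$. Choose $q_j\in\mathcal P_{j+2}$ with
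$$
\mathcal L(\rho^{b,0}q_j)=\mathcal L(\tilde u_j-K_j).
$$
Then $\tilde u_j=K_j+\rho^{b,0}q_j$. This completes the induction and proves \eqref{eq:poly}.

Now let $\partial^\alpha$ be a partial derivative in $z,\bar z$ of weight $m$. By \eqref{eq:equal},
$$
\big(\partial^\alpha(u\circ A_b-h_b)\big)(\delta_rz)=r^{4-m}\,\partial^\alpha\tilde u^{b,r}(z),\qquad z\in T^{b,r},\ r>0.
$$
By \eqref{eq:poly}, $\partial^\alpha\tilde u_j=0$ for $j<m-4$. So the smooth function $(\partial^\alpha\tilde u^{b,r})\circ F^{b,r}$ of $(b,r,\zeta,y)$ is $O(r^{m-4})$, and the right-hand side is bounded uniformly in $b,r,z$. By the covering property in Step 3, every derivative of $u$ is bounded on $O_p\cap\Omega$. Hence $u\in C^\infty(\cO)$.

Letting $r\to0$ in \eqref{eq:equal}, we see that $u\circ A_b=h_b+\tilde u_0+O_5$. Thus $b$ is a tangency of $u$. Since $(\rho^{b,0},\tilde u_0)$ is close to $(\rho_*,u_*)$, Lemma \ref{lem:quartic} and the last assertion of Theorem \ref{thm:normal} show that $\gamma(b)$ is close to $\gamma(p)<1$. So $u$ is elliptic.

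\step{Step 5}{Real analytic data.}
Let $\mathcal U$ be an open neighborhood on which the preceding steps apply, and suppose that $\partial\Omega$ and $\phi$ are real analytic. Near $\partial\Omega$ we can write $\rho=e^{k_1}\rho'$ and $\Phi=\Phi'+k_2\rho'$, with $\rho',\Phi'$ real analytic and $k_1,k_2$ smooth. Approximating $k_1,k_2$ by polynomials near $\partial\Omega$, we may assume that $\rho$ and $\Phi$ themselves are real analytic there, without changing $\Omega$ or $\phi$ and without leaving $\mathcal U$.

For fixed $b$, replace $\mu$ in the definition of $v$ by its second order Taylor polynomial at $b$. This changes $v^{b,r}$ by a multiple of $\rho^{b,r}$ which is smooth in $(r,z)$, and makes it real analytic in $(r,z)$ near $\{\rho^{b,r}=0\}$. By Theorem \ref{thm:RH}(ii), $\tilde u^{b,r}(z)$ is real analytic in $(r,z)$, and $u$ is real analytic on $\cO\setminus S$.

In particular $|\tilde u_j|\le C^{j+1}$ on a fixed small ball in the interior of $T^{b,0}$. As $\tilde u_j$ has degree at most $j+4$, the Bernstein--Walsh inequality gives $|\tilde u_j|\le C_1^{j+1}$ on the unit polydisc of the complexification of $\R^{2n}$. By homogeneity, $\sum\tilde u_j$ converges near $0$ to a real analytic function. By \eqref{eq:equal}, this function agrees with $u\circ A_b-h_b$ on an open set accumulating at $0$. By the identity theorem it agrees with it on all of $A_b^{-1}(\Omega)$ near $0$. Thus $u$ is real analytic at $b$, and Theorem \ref{thm:A} is proved.\qed

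\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Stability does not tell us that perturbed solutions are close to the given one in any norm stronger than the uniform norm. For this reason we use only nonnegative perturbations, which increase the solution.

Let $p$ be a tangency of the smooth solution $u_0$, with $\gamma=\gamma(p)\ge1$. Since $|z_n|^2-2x^2$ is pluriharmonic, we may assume by \eqref{eq:normal} that
$$
p=0,\qquad \rho=-x+Q_\gamma+O_3,\qquad u_0=2x^2+|z''|^2+O_5 .
$$
Put $\kappa(c):=c/(2+c^2)$.

\begin{lemma}\label{lem:jets}
Let $\varepsilon\ge0$ and $c_1>0$. Let $u\ge u_0$ be a smooth solution whose boundary values differ from $u_0+\varepsilon Q_{c_1}^2$ by a function which is flat at $p$. Then $u=O_4$, and $p$ is a tangency of $u$ whose kernel is the $z_1$-axis. Its invariant $c$ satisfies
\begin{equation}\label{eq:kappa}
\kappa(c)=\kappa_\varepsilon:=\frac{2\gamma+\varepsilon c_1}{2(2+\gamma^2)+\varepsilon(2+c_1^2)},
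\end{equation}
and the part of $u$ of weight $4$ is determined by $\varepsilon$, $c_1$ and $c$.
\end{lemma}

\begin{proof}
Up to a flat function, $u-u_0=\varepsilon Q_{c_1}^2-\rho q$, where $q=q_0+q_1+q_2+O_3$ with $q_j\in\mathcal P_j$. The part of $u-u_0$ of lowest weight is nonnegative on $\{x>Q_\gamma\}$. Thus $q_0\ge0$. Since $u_{1\bar1}(p)=-q_0$ is also nonnegative, $q_0=0$. Then $q_1$ is a nonnegative real linear function of $z_1$, so $q_1=0$. Next, the real linear function $q_2(0,z')$ is nonnegative for $x>0$, so it is a nonnegative multiple of $x$. The part of $u$ of weight $4$ is therefore
$$
u_4=|z''|^2+Ax^2+xB(z_1)+C(z_1),\qquad A\ge2,
$$
with $B$ quadratic and $C$ quartic. In particular $p$ is a tangency of $u$ with the stated kernel.

The part of weight $2$ of $\det H_u=0$ is $2A(xB_{1\bar1}+C_{1\bar1})=|\partial_1B|^2$. Hence $B$ and $C-B^2/4A$ are harmonic, and for some $c\in\C$,
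$$
u_4=|z''|^2+A(x+Q_c-Q_\gamma)^2+K(z_1),\qquad K\text{ harmonic}.
$$
Setting $x=Q_\gamma$ gives $K=2Q_\gamma^2+\varepsilon Q_{c_1}^2-AQ_c^2$. The coefficients of $|z_1|^4$ and $z_1^3\bar z_1$ in $K$ vanish, which means that
$$
A(2+|c|^2)=2(2+\gamma^2)+\varepsilon(2+c_1^2),\qquad Ac=2\gamma+\varepsilon c_1 .
$$
So $c$ is positive, satisfies \eqref{eq:kappa}, and determines $A$ and $K$. By the last assertion of Theorem \ref{thm:normal}, $c$ is the invariant of the tangency.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $p$ be a hyperbolic tangency of a smooth solution $u$. Then $p$ has a neighborhood $N$ with the following property. Let $u'\ge u$ be a smooth solution with $u'>u$ on $\partial\Omega\setminus N$, and suppose that $p$ is a tangency of $u'$ with the same kernel and with invariant $c>1$. Then $u'-u$ is not $O_m$ for any $m>\pi/\arccos(1/c)$.
\end{lemma}

\begin{proof}
We first show that $u'>u$ on $\Omega$ near $p$. Use canonical coordinates for $u$. By \eqref{eq:R}, we have $R_i^2\rho<0$ and $R_1^2\rho\ge1$ near $p$. Fix a small $r>0$ and put $N:=\{|z|<r/2\}$. Starting from $z\in N\cap\Omega$, follow for time $r$ one of the fields $\pm R_i$ along which $\rho$ does not increase initially. By concavity the path stays in $\Omega$. Then follow one of the fields $\pm R_1$ along which $\rho$ does not decrease initially. By convexity the path reaches $\partial\Omega$ in time $O(\sqrt r)$, and it does so at a point with $|\im z_1|>r/2$. Thus $z$ is joined to $\partial\Omega\setminus N$ by a path which lies in a leaf of $u$ and stays near $p$.

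Suppose that $u=u'$ at a point of this path in $\Omega$. Then $H_{u'}\ge H_u$ there, so $H_{u'}$ has rank $n-1$ nearby. On the local leaf of $u'$ through that point, $u'-u$ is nonnegative and superharmonic, hence zero. So $u$ is harmonic on this curve, which is therefore also a local leaf of $u$. It follows that $u=u'$ along the whole path, contrary to the assumption at its endpoint. Hence $u'>u$ on $N\cap\Omega$.

Now use canonical coordinates and the fields $R_\zeta$ for $u'$, and put $E(\zeta):=\exp(R_\zeta)(p)$. Then
$$
E(\zeta)=(\zeta,O(|\zeta|^2)),\qquad \rho(E(\zeta))=Q_c(\zeta)+O(|\zeta|^3).
$$
The form $Q_c$ is negative on the open sector of opening $\arccos(1/c)$ about the positive imaginary axis. Fix $\vartheta<\arccos(1/c)$ with $m>\pi/\vartheta$. For small $\delta$, the map $E$ sends
$$
\Gamma:=\{0<|\zeta|\le\delta,\ |\arg(-i\zeta)|\le\vartheta/2\}
$$
into $N\cap\Omega$. Since the fields $R_\zeta$ commute on $\cO$, and the trajectories defining $E|_\Gamma$ stay in $\cO$, we have $dE_\zeta(\dot\zeta)=R_{\dot\zeta}$ on $\Gamma$. So $E$ maps $\Gamma$ holomorphically into a leaf of $u'$, and $(u'-u)\circ E$ is positive and superharmonic there. By the minimum principle it dominates a positive multiple of $\re\big((-i\zeta)^{\pi/\vartheta}\big)$ on $\Gamma$. Hence it is not $O(|\zeta|^m)$.
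\end{proof}

\begin{lemma}\label{lem:uc}
Let $p$ be an elliptic tangency of a smooth solution $u'$, and let $N_0$ be an open neighborhood of $p$ in $\partial\Omega$. Then $p$ has a neighborhood $N_1$ in $\cO$ with the following property. If $u\le u'$ is a smooth solution which equals $u'$ on $N_0$ and has an elliptic tangency at $p$, then $u=u'$ on $N_1$.
\end{lemma}

\begin{proof}
Let $N_1=\bigcup D_y$ be given by Lemma \ref{lem:ell} for $u'$, chosen so that $\Sigma\cap\Omega$ is connected and $N_1\cap\partial\Omega\subset N_0$. On any disc leaf of $u$ with boundary in $N_0$ the maximum principle gives $u'\le u$, and hence $u=u'$. In particular $u=u'$ near $p$. So the open set
$$
\mathcal G:=\{y\in\Sigma\cap\Omega: u=u'\text{ on a neighborhood of }D_y\text{ in }\cO\}
$$
is not empty. If $y\in\Sigma\cap\Omega$ is a limit of points of $\mathcal G$, then $H_u=H_{u'}$ on $D_y$. Thus $D_y$ is a disc leaf of $u$. By Reeb stability, a neighborhood of $D_y$ is filled by disc leaves of $u$ with boundary in $N_0$, so $y\in\mathcal G$. Therefore $\mathcal G=\Sigma\cap\Omega$.
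\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $u_0$ is stable. For $c>0$ we have $\kappa(c)>1/3$ exactly when $1<c<2$, and $\kappa(1)=\kappa(2)=1/3$. Moreover, $\kappa(c)=\kappa(c')$ exactly when $c'=c$ or $c'=2/c$. We distinguish two cases.

\step{Case 1}{$1\le\gamma\le2$.}
Choose $c_1\in(1,2)$ with $\kappa(c_1)\ne\kappa(\gamma)$. For $\varepsilon>0$ the number $\kappa_\varepsilon$ lies strictly between $\kappa(\gamma)$ and $\kappa(c_1)$, and it is strictly monotone in $\varepsilon$. So we can fix an arbitrarily small $\varepsilon>0$ such that each root of $\kappa(c)=\kappa_\varepsilon$ satisfies $c>1$ and $\arccos(1/c)\notin\pi\mathbb Q$. For small $t>0$ the solution with boundary values
$$
u_0+\varepsilon Q_{c_1}^2+te^{-1/|z|^2}
$$
is smooth, and Lemma \ref{lem:jets} applies to it. There are at most two roots $c$. Hence two different values of $t$ give solutions $u\le u'$ with the same invariant $c$, and then $w:=u'-u=O_5$.

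Since $w>0$ on $\partial\Omega\setminus\{p\}$, Lemma \ref{lem:hyp} shows that $w$ is not flat at $p$. Pass to canonical coordinates for $u$, and let $w_m\ne0$, $m\ge5$, be the part of $w$ of lowest weight. The part of weight $m-2$ of $\det H_{u'}-\det H_u=0$ says that $w_m$ is harmonic in $z_1$. Since $w|_{\partial\Omega}$ is flat at $p$, the polynomial $w_m$ is divisible by $x-Q_c$.

Fix $z'$ with $w_m(\cdot,z')\not\equiv0$. The part of highest degree of this polynomial has the form $\re(az_1^k)$ with $a\ne0$ and $k\ge2$, and it is divisible by $Q_c$. It therefore vanishes on two lines meeting at the angle $\arccos(1/c)$. This forces $k\arccos(1/c)\in\pi\mathbb Z$, a contradiction.

\step{Case 2}{$\gamma>2$.}
Let $N$ be given by Lemma \ref{lem:hyp} for $u_0$. Choose a smooth $\psi\ge0$ on $\partial\Omega$ which vanishes on a neighborhood $N_0$ of $p$ and is positive outside $N$. For some $t_0>0$, the solutions $u_t$ with boundary values $u_0+t\psi$, $0<t\le t_0$, are smooth. By Lemma \ref{lem:jets} with $\varepsilon=0$, we have $u_t-u_0=O_4$, and $p$ is a tangency of $u_t$ with invariant $\gamma$ or $2/\gamma$. The first possibility contradicts Lemma \ref{lem:hyp}, because $\pi/\arccos(1/\gamma)<3$. So $p$ is an elliptic tangency of every $u_t$.

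By Lemma \ref{lem:uc}, $u_t=u_{t_0}$ on a neighborhood of $p$ which does not depend on $t$. Since $0\le u_t-u_0\le t\max\psi$, it follows that $u_0=u_{t_0}$ near $p$. Then $p$ is an elliptic tangency of $u_0$, again a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:C} and \ref{thm:D}}\label{sec:CD}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorems \ref{thm:A} and \ref{thm:B}, it suffices to show that a fibered solution whose tangencies are all elliptic is an elliptic solution. Its set $S$ of tangencies is not empty. Otherwise $\pi|_{\partial\Omega}$ would be a submersion, and its image would be a compact open subset of a connected noncompact manifold.

In the notation of Lemma \ref{lem:ell}, $\pi$ is constant on each $D_y$ and is injective on $\Sigma\cap\cO$ near $p$. So each point of $S$ is isolated in its fiber. Consequently the leaves in $\cO\setminus S$ are compact components of fibers, and they are transversal to $\partial\Omega$. By Ehresmann's theorem their diffeomorphism type is locally constant on the connected set $\cO\setminus S$. Near $S$ they are discs, so they are all discs.
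\end{proof}

For the example $|z_2+az_1^2|^2$ on the unit ball we may take $Z=\partial_1-2az_1\partial_2$ and $\rho=|z|^2-1$. Then $Z\rho=\bar z_1-2az_1\bar z_2$. The circle $\{z_1=0\}$ in the sphere consists of tangencies with $\gamma=2|a|$, and there are no other tangencies if $|a|<1/2$. This gives the assertion made after Theorem \ref{thm:C}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
A semipositive Hermitian form with kernel $\C e$ is a fibered solution, with $\pi$ the linear projection along $e$. Its tangencies are the points $p$ with $e\in T_p^{1,0}\partial\Omega$, and at such a point
$$
\gamma(p)=\frac{|\sum\rho_{jk}(p)e_je_k|}{H_\rho(e,e)(p)} .
$$
Theorem \ref{thm:C} now gives the characterization in (i). It also shows that all these forms are elliptic solutions if $\Omega$ is strongly linearly convex. The first assertion of (i) follows from Theorem \ref{thm:A} after dividing the boundary values by $C$.

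For (ii), assume that $a=0$ and that $H_\Phi(0)$ is diagonal, with eigenvalues $\lambda_1<\lambda_2\le\dots\le\lambda_n$. Let $h$ be the pluriharmonic part of the second order Taylor polynomial of $\Phi$ at $0$. As $r\to0$, the functions $r^{-2}(\Phi-h)(rz)-\lambda_1$ converge in $C^\infty$ on the unit sphere to $\sum_{j\ge2}(\lambda_j-\lambda_1)|z_j|^2$. This is an elliptic solution on the unit ball, so Theorem \ref{thm:A} applies for small $r$. In both (i) and (ii), real analyticity also follows from Theorem \ref{thm:A}.
\end{proof}

\appendix
\section{Canonical coordinates at a tangency}\label{app}

For a Hermitian form $A$ on $\C^{n-1}$ we abbreviate $A(z',z')$ to $A(z')$.

\begin{lemma}\label{lem:quartic}
Let $w\in\mathcal P_4$ satisfy $\det H_w\equiv0$, and suppose that the constant Hermitian form $A=(w_{j\bar k})_{j,k\ge2}$ is positive definite. Then $w-A(z'+az_1^2)$ is pluriharmonic for a vector $a\in\C^{n-1}$ which depends continuously on $w$.
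\end{lemma}

\begin{proof}
Choose $a$ so that the monomials $z_1^2\bar z_j$, $j\ge2$, have the same coefficients in $w$ and in $A(z'+az_1^2)$. Take $z'+az_1^2$ as the new variable $z'$. Up to pluriharmonic terms we then have
$$
w=A(z')+|z_1|^2l(z')+C(z_1),
$$
with $l$ real linear and $C$ quartic. Setting $z_1=0$ in $\det H_w=0$ gives $l=0$. The same equation then gives $C_{1\bar1}=0$.
\end{proof}

\begin{theorem}\label{thm:normal}
Let $p$ be a tangency of a smooth solution $u$. After a polynomial automorphism of $\C^n$, multiplication of $\rho$ by a positive constant, and subtraction of a pluriharmonic polynomial from $u$, we have $p=0$ and \eqref{eq:normal} holds.

Moreover, suppose that in some holomorphic coordinates centered at $p$ we have $\rho=\varrho+O_3$ with $\varrho\in\mathcal P_2$, and $u=A(z'+az_1^2)+O_5$ up to pluriharmonic terms. Then $\varrho(z_1,-az_1^2)$ is a positive multiple of $Q_c(z_1)$ for some $c$ with $|c|=\gamma(p)$.
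\end{theorem}

\begin{proof}
We begin with the second assertion. Taking $z'+az_1^2$ as the new $z'$, we may assume that $a=0$. Then $u_{1\bar k}=O_2$ for $k\ge2$. The equations $H_u(Z,\partial_k)=0$, $k\ge2$, show that $L$ is spanned by a field $Z=\partial_1+\sum_{j\ge2}O_2\,\partial_j$. Hence $Z\rho=\partial_1\varrho+O_2$, and $\gamma(p)=|\varrho_{11}|/\varrho_{1\bar1}$. Here $\varrho_{1\bar1}>0$ by strong pseudoconvexity. This is the second assertion.

For the first, choose affine coordinates and a positive multiple of $\rho$ such that
$$
p=0,\qquad H_u(0)={\rm diag}(0,1,\dots,1),\qquad d\rho(0)=-dx,\qquad \rho_{1\bar1}(0)=1 .
$$
The only possible terms of $u$ of weight at most $3$ which are not pluriharmonic are $z_1^2\bar z_1$ and its conjugate. They are absent, because the part of $\det H_u$ of weight $1$ vanishes. The part of $\det H_u$ of weight $2$ vanishes as well, so Lemma \ref{lem:quartic} applies to the part of $u$ of weight $4$. After the substitution $z'\mapsto z'+az_1^2$ we obtain $u=|z'|^2+O_5$ up to a pluriharmonic polynomial, and $\rho=-x+Q_c+O_3$ for some $c\in\C$. A rotation of $z_1$ makes $c\ge0$, and then $c=\gamma(p)$ by the second assertion.
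\end{proof}

\end{document}
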